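\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[centering]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{Finitely presented groups with prescribed multiply transitive actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $I$ be a non-empty recursively enumerable set of integers $k\geq 3$. We construct a finitely presented group whose $3$-transitive actions can be listed completely. Up to automorphisms there is one for each $k\in I$, and it is faithful and $k$-transitive but not $(k+1)$-transitive. Consequently every positive integer is the transitivity degree of an infinite finitely presented group, and there is a finitely presented group of infinite transitivity degree that is not highly transitive. This answers two questions of Hull and Osin within the class of finitely presented groups.
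\end{abstract}

\section{Introduction}

An action on a set with at least $k$ points is \textbf{$k$-transitive} if any $k$-tuple of distinct points can be sent to any other. A group is \textbf{highly transitive} if it has one faithful action that is $k$-transitive for every $k$. The \textbf{transitivity degree} $td(G)$ is the supremum of the integers $k$ for which $G$ has a faithful $k$-transitive action.

Many groups are highly transitive. Examples are non-abelian free groups \cite{McD,Dix}, countable acylindrically hyperbolic groups with trivial finite radical \cite{HO}, and many groups acting on trees \cite{FLMMS}. Upper bounds are much harder to obtain, because they concern all actions of a group at once. Le Boudec and Matte Bon \cite{LBMB} classified the $3$-transitive actions of groups with a suitable non-topologically free action on the circle or on the boundary of a tree, and deduced that $td(G)\leq 3$ for these groups. Rybak \cite{Ryb} extended the second case to hyperbolic spaces. The highly transitive actions of the Higman--Thompson groups $V_d$ were classified in \cite{LBMB2}.

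Whenever these works determine the transitivity degree of an infinite group, it is $1$, $2$, $3$ or $\infty$. Hull and Osin \cite{HO} asked whether other values occur, and whether a group of infinite transitivity degree must be highly transitive. The first problem is recorded as open in \cite{Ryb}, and the second in \cite{FLMMS}. The appendix of \cite{LBMB} shows that a counterexample to the second cannot satisfy a non-trivial mixed identity.

\subsection{Prescribing the $3$-transitive actions}

We show that finite presentability leaves the degrees of the $3$-transitive actions essentially unconstrained. Two actions are \textbf{conjugate} if there is an equivariant bijection between them.

\begin{thm}\label{t-main}
Let $I$ be a non-empty recursively enumerable set of integers $k\geq 3$. There are a finitely presented group $G$ and faithful actions of $G$ on infinite sets $\Omega_k$, $k\in I$, such that:
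\begin{enumerate}
\item the action on $\Omega_k$ is $k$-transitive but not $(k+1)$-transitive;
\item every $3$-transitive action of $G$ is conjugate to one of these actions precomposed with an automorphism of $G$.
\end{enumerate}
Moreover $G$ has solvable word problem, $G=N\rtimes\Z$ with $N$ simple, and $G$ can be chosen to contain any given finitely generated group with solvable word problem.
\end{thm}

Take $I=\{k\}$. Since $td(\Z)=1$ and Thompson's group $T$ has transitivity degree $2$ \cite{LBMB}, we obtain:

\begin{cor}
Every positive integer is the transitivity degree of an infinite finitely presented group.
\end{cor}

Taking $I$ infinite gives:

\begin{cor}
There is a finitely presented group that has a faithful $k$-transitive action for every $k$, but has no highly transitive action.
\end{cor}

Our method does not decide the following.

\begin{question}
Can the groups in these two corollaries be chosen finitely presented and simple?
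\end{question}

\subsection*{Outline of proofs and organization}

The group $G$ is an ascending HNN extension of a group $M$ along a self-embedding $\varphi\colon M\to A<M$. The group $M$ is obtained from $A$ by adding one generator and infinitely many relations, which force most of its subgroups to be everything. The group $A$ is a wreath-like envelope of $M$ itself, and contains a machine that enforces the relations of $\varphi(M)$. As $M$ and $\varphi(M)$ are conjugate in $G$, all the relations of $M$ then follow from finitely many.

The main difficulty is that $M$ and $A$ are defined in terms of each other. We impose the relations by attaching Euclidean polygons to a CAT(0) complex. This allows us to show that words of length $\ell$ in $M$ depend only on words of length $8\ell$ in $A$. These in turn depend only on words of length $8\ell/100$ in $M$, so the circular definition has a computable solution.

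Section \ref{s-class} lists the properties required of $M$ and deduces Theorem \ref{t-main}. Section \ref{s-poly} contains the geometry, Section \ref{s-env} defines the envelope, and Section \ref{s-fix} constructs $M$.

Several ideas come from earlier work. Building transitive actions one partial bijection at a time is classical \cite{McD,Dix,HO}. Forcing subgroups to be everything by iterated quotients is Olshanskii's method \cite{Ols}. Olshanskii and Sapir \cite{OS} constructed a finitely presented ascending HNN extension of an infinite group of bounded exponent, and self-embeddings were recently used for higher finiteness properties in \cite{BM}. Section \ref{s-env} combines a variant of Higman's rope trick \cite{Hig} with the constructions of \cite{Rips,NN}.

\section{Preliminaries}

We write $[g,h]=ghg^{-1}h^{-1}$, and $F(S)$ for the free group on $S$. A subgroup $A\leq M$ is \textbf{malnormal} if $A\cap gAg^{-1}=1$ for all $g\notin A$.

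Point stabilizers of $2$-transitive actions are maximal subgroups. A non-abelian normal subgroup of a $3$-transitive permutation group is $2$-transitive \cite[Theorem 7.2A]{DM}. By Neumann's lemma \cite{Neu}, a group is never a finite union of cosets of subgroups of infinite index. In particular, in a transitive action on an infinite set, every finite subset is disjoint from one of its translates.

We use Kleene's recursion theorem \cite[Chapter 11]{Rog}: for every computable transformation of programs, some program enumerates the same set as its transform. We also use the following consequence of \cite[Theorem 1.1]{BORS}, where the overgroup has a recursive isoperimetric function.

\begin{thm}[Birget--Olshanskii--Rips--Sapir]\label{t-BORS}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
\end{thm}

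\section{Self-embeddings and $3$-transitive actions}\label{s-class}

Fix $I$ as in Theorem \ref{t-main}. The following is proved in Section \ref{s-fix}.

\begin{thm}\label{t-M}
There are a finitely generated group $M$ with solvable word problem, a proper subgroup $A$, an embedding $\varphi\colon M\to A$, and subgroups $H_k\leq M$ for $k\in I$, such that
\[G=\langle M,t\mid tmt^{-1}=\varphi(m),\ m\in M\rangle\]
is finitely presented and the following hold. Write $D_k=\varphi(H_k)$, let $\omega_k$ be the base point of $M/H_k$, and let $Z$ be the centralizer of $\varphi(M)$ in $A$.
\begin{enumerate}[label=(A\arabic*)]
\item $A$ is malnormal, and $\langle a,y\rangle$ is infinite whenever $1\neq a\in A$ and $y\in M\setminus A$.
\item For $g\in A\setminus Z\varphi(M)$, the subgroups $\varphi(M)$ and $g\varphi(M)g^{-1}$ commute and intersect trivially. There is at least one such element $g=\sigma$.
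\item $M$ is $k$-transitive on $M/H_k$. Moreover $H_k\cap A=D_k$, and $H_k\cap gAg^{-1}=1$ for $g\notin H_kA$.
\item For $g\in M\setminus A$, the set $A\omega_k\cap gA\omega_k$ has at most $k$ points, and is empty for all but finitely many $k$.
\item Let $y\in M\setminus A$, and let $L\leq A$ be finitely generated and non-abelian, with no finite orbit on any $A/D_k$. Then $\langle y,L\rangle=M$.
\end{enumerate}
The group $M$ can be chosen to contain any given finitely generated group with solvable word problem.
\end{thm}

Put $M_j=t^{-j}Mt^j$ and $N=\bigcup_j M_j$, so that $G=N\rtimes\langle t\rangle$. Every word can be rewritten as $t^{-i}mt^j$ with $m\in M$, so $G$ has solvable word problem. The groups $\langle a,y\rangle$ in (A1) are non-abelian by malnormality. By (A2) the set $Z\omega_k$ is infinite, and hence $H_k\neq1$ by (A3). We will often use the following consequence of (A2):
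\begin{equation}\label{e-dag}
g\in A \text{ and } g\varphi(M)g^{-1}\cap\varphi(M)\neq 1\quad\Longrightarrow\quad g\in Z\varphi(M).
\end{equation}

\begin{lem}\label{l-simple}
The group $N$ is simple, and lies in every non-trivial normal subgroup of $G$.
\end{lem}

\begin{proof}
Let $1\neq R\lhd N$ and $b\in M\setminus A$. For all large $j$, the group $R_j=t^jRt^{-j}$ contains $\varphi(a)$ for some $1\neq a\in A$. Put $L_0=\langle a,bab^{-1}\rangle$, which is infinite and non-abelian. Then $R_j$ contains $L=\varphi(L_0)\times\sigma\varphi(L_0)\sigma^{-1}$ and $y=b\varphi(a)b^{-1}\notin A$. A finite index subgroup of $L$ meets two distinct $A$-conjugates of $\varphi(M)$ non-trivially, so it lies in no $A$-conjugate of any $D_k$. By (A5), $M\leq R_j$. Thus $M_j\leq R$ for all large $j$, and $R=N$.

An element of $G\setminus N$ conjugates some $M_j$ to a proper subgroup or overgroup of itself. So $N$ has trivial centralizer, and the second claim follows.
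\end{proof}

\begin{lem}\label{l-degree}
Let $J_k=\langle H_k,t\rangle$. The action of $G$ on $\Omega_k=G/J_k$ is faithful and $k$-transitive, but not $(k+1)$-transitive.
\end{lem}

\begin{proof}
By (A3), $t^{-1}H_kt\cap M=H_k$. Hence $J_k\cap M_j=t^{-j}H_kt^j$, and $\Omega_k$ is the increasing union of the sets $M_j\omega_k$, each a copy of $M/H_k$. So the action is $k$-transitive, and it is faithful by Lemma \ref{l-simple}.

Let $E\subset A\omega_k$ be a set of $k+1$ points containing $\omega_k$ and $\sigma\omega_k$. Suppose that $g\in M_j$, $j\geq0$, fixes $E$ pointwise. Then $t^jgt^{-j}\in M$ fixes $t^jE\subset A\omega_k$ pointwise, so it lies in $A$ by (A4). It fixes $\omega_k$, so it lies in $D_k\leq\varphi(M)$, and $g\in M_{j-1}$. Descending to $j=0$ gives $g\in D_k\cap\sigma D_k\sigma^{-1}=1$. Thus $E$ has trivial pointwise stabilizer in the normal subgroup $N$. On the other hand $D_k\neq 1$ fixes the infinite set $Z\omega_k$ pointwise. So $G$ is not $(k+1)$-transitive.
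\end{proof}

\begin{prop}\label{p-class}
Every point stabilizer $J$ of a $3$-transitive action of $G$ is conjugate to $\langle H_k,zt\rangle$ for some $k\in I$ and $z\in Z$.
\end{prop}

\begin{proof}
Since $G/N$ is abelian, Lemma \ref{l-simple} shows that the action is faithful. So $N$ is $2$-transitive, and $J_N=J\cap N$ is a non-trivial maximal subgroup of $N$. Also $J$ meets $Nt$. After conjugating $J$, we may assume that $J_0=J\cap M$ is non-trivial and that $J$ contains an element $\theta\in tM$. Then
\[\theta M\theta^{-1}=\varphi(M),\qquad M_j=\theta^{-j}M\theta^j,\qquad J\cap M_j=\theta^{-j}J_0\theta^j\quad(j\geq0).\]
In particular $J_0\neq M$.

\smallskip\emph{Step 1: $J_0$ is not contained in $A$.}
Suppose it is. We show by induction on $j\geq0$ that if $g\in M_j$ normalizes $J\cap M_j$, then $gMg^{-1}$ equals $M$ or commutes with $M$. This is clear for $j=0$. For $j\geq1$, the group $J\cap M_j$ is a non-trivial subgroup of $\theta^{-j}A\theta^j$, so $g\in\theta^{-j}A\theta^j$ by malnormality. By (A2), either $gM_{j-1}g^{-1}$ commutes with $M_{j-1}\supseteq M$, or $g$ acts on $M_{j-1}$ as conjugation by some $m\in M_{j-1}$. In the latter case $m$ normalizes $J\cap M_{j-1}$, and the induction hypothesis applies.

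Hence $M$ is normal in the group $R$ generated by its $J_N$-conjugates. By maximality $RJ_N=N$, so $R\lhd N$. Lemma \ref{l-simple} now gives $M=R=N$, which is false.

\smallskip\emph{Step 2: the union $\Delta$ of the finite $J_0$-orbits in $\bigsqcup_k M/H_k$ is finite, non-empty, and contained in $\bigsqcup_kA\omega_k$.}
Choose $y\in J_0\setminus A$ and $1\neq a\in\theta J_0\theta^{-1}\leq J_0\cap A$. Let $L\leq J_0$ be any finitely generated subgroup containing $a$, $y$ and the infinite subgroup $\theta\langle a,y\rangle\theta^{-1}$ of $A$. Let $\Delta(L)$ be the union of its finite orbits.

Since $\langle y,\theta L\theta^{-1}\rangle\leq J_0\neq M$, (A5) shows that a finite index subgroup of $\theta L\theta^{-1}$ lies in an $A$-conjugate of some $D_k$. By \eqref{e-dag}, this is a $\varphi(M)$-conjugate. So a finite index subgroup of $L$ lies in an $M$-conjugate of $H_k$, and $\Delta(L)\neq\varnothing$.

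By (A3), $A$ acts freely outside $\bigsqcup_kA\omega_k$, so $\Delta(L)$ is contained in this set. Being $y$-invariant, $\Delta(L)$ is finite by (A4). Therefore $\Delta(L)$ is independent of $L$ once $L$ is large enough, and it is then equal to $\Delta$.

\smallskip\emph{Step 3: $J_0$ is conjugate in $M$ to some $H_k$.}
Write $\St(\delta)$ for the stabilizer in $M$ of $\delta\in\Delta\cap A\omega_k$. The group $\St(\delta)\cap A$ is an $A$-conjugate of $D_k$ and contains a finite index subgroup of $\theta J_0\theta^{-1}$. By \eqref{e-dag}, there is $\delta'\in\Delta\cap A\omega_k$ with $\theta^{-1}\St(\delta)\theta\cap M=\St(\delta')$. Take a periodic point $\delta$ of the map $\delta\mapsto\delta'$, of period $p$. Then $\theta^{-p}\St(\delta)\theta^p\cap M=\St(\delta)$. Put
\[\widehat H=\bigcup_{j\geq0}\theta^{-pj}\St(\delta)\theta^{pj}.\]
As in Lemma \ref{l-degree}, $\widehat H\cap M=\St(\delta)$ and $N$ is $k$-transitive on the infinite set $N/\widehat H$.

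The $J_N$-orbit $E$ of the base point has at most $|\Delta|$ elements. By maximality, $J_N$ is the setwise stabilizer of $E$, so $N$ is $2$-transitive on the set of translates of $E$. Some translate is disjoint from $E$. If $|E|\geq2$, then another translate meets $E$ without being equal to it, which is impossible. So $J_N=\widehat H$ and $J_0=\St(\delta)$.

\smallskip\emph{Step 4.}
Conjugating by an element of $M$, we may assume that $J_0=H_k$ and $J=\langle H_k,mt\rangle$ with $m\in M$. Then $mD_km^{-1}\leq H_k$, so $m\in H_kA$ by (A3), and we may take $m\in A$. By \eqref{e-dag}, $m=z\varphi(m')$ with $z\in Z$ and $m'H_km'^{-1}\leq H_k$. A point stabilizer of $M$ in $M/H_k$ fixes only one point, so $m'\in H_k$. As $mt=ztm'$, we get $J=\langle H_k,zt\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
For $z\in Z$, the identity of $M$ and $t\mapsto zt$ define a surjective endomorphism of $G$. It is injective by Lemma \ref{l-simple}, and it sends $J_k$ to $\langle H_k,zt\rangle$. The theorem follows from Lemmas \ref{l-simple} and \ref{l-degree} and Proposition \ref{p-class}.
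\end{proof}

\section{Imposing relations by polygons}\label{s-poly}

In this section $S$ is a finite set and $\Sigma=S\sqcup\{b\}$. An \textbf{$S$-group} is a quotient $A$ of $F(S)$. We write $|a|$ for the word length and $B(r)$ for the ball of radius $r$ in $A$. All constants below are computed from finite data and \emph{do not depend on $A$}.

\subsection{Labelled complexes}\label{ss-lab}

Let $\cK$ be a finite connected piecewise Euclidean complex of dimension at most $2$, with a base vertex $o$. We assume that the links of all other points have girth at least $2\pi$. We also assume that edge lengths are real algebraic, so that lengths and angles can be compared effectively.

A \textbf{labelling} assigns an element of $F(S)$ to each path in the link $\cL$ of $o$. It must be multiplicative, invariant under homotopy with fixed endpoints, and trivial on paths inside any member of some finite partition of $\cL$ into intervals. Let $\beta$ be a bound on the lengths of the labels of paths of length at most $\pi$.

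Given an $S$-group $A$, the labelling defines a covering $\cL_A=\cL\times A$ of $\cL$. It also defines a complex of groups over $\cK$ whose only non-trivial local group is $A$, at $o$. Its fundamental group $\Gamma=\Gamma(\cK,A)$ is that of the space obtained by removing a small open ball around $o$ and gluing the resulting copy of $\cL$ to a presentation complex of $A$ according to the labels. Thus $\Gamma$ is obtained from the finitely presented group $\Gamma(\cK,F(S))$ by adding the relations of $A$.

Suppose that $\cL_A$ has girth at least $2\pi$. The complex of groups is then non-positively curved, so it is developable \cite[Theorem III.$\mathcal C$.4.17]{BH}. This means that $A$ embeds in $\Gamma$, and that $\Gamma$ acts on a complete CAT(0) complex $X$ with quotient $\cK$. A lift of $o$, still denoted $o$, has stabilizer $A$ and link $\cL_A$. Points outside $\Gamma o$ have trivial stabilizers, so a non-trivial element of $A$ fixes only $o$.

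For $p=ho$ and $g\in\Gamma$, define $\pi_p(g)\in hA$ as follows. If $go=p$, put $\pi_p(g)=g$. Otherwise the direction of $[p,go]$ at $p$ is $h(\xi,a)$ for some $(\xi,a)\in\cL_A$, and we put $\pi_p(g)=ha$. Set
\[\Pi(g)=\{1\}\cup\{\pi_p(1)^{-1}\pi_p(g):p\in\Gamma o\}\subset A,\qquad \tau(g)=\max_{a\in\Pi(g)}|a|.\]
The elements of $\Pi(g)$ coming from points $p\in[o,go]$ are the \textbf{turn labels} of $g$. The others lie in $B(\beta)$, because a geodesic missing $p$ subtends a distance less than $\pi$ in the link of $p$. By equivariance,
\begin{equation}\label{e-Pi}
\Pi(gh)\subset\Pi(g)\Pi(h),\qquad \Pi(g^{-1})=\Pi(g)^{-1},\qquad \Pi(a)=\{1,a\}\quad(a\in A).
\end{equation}

A \textbf{labelled loop} is a piecewise linear loop in $\cK$ based at $o$, with algebraic break points, together with an $S$-word at each visit to $o$, the two ends included. It represents an element $g\in\Gamma$ and lifts to a path from $o$ to $go$. This path is geodesic if and only if the loop is locally geodesic away from $o$ and the word $a$ at each interior visit differs in $A$ from the labels of all paths of length less than $\pi$ in $\cL$ between the two directions involved. The last condition is a finite list of inequations of length at most $|a|+\beta$.

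Every $g\notin A$ is represented by a geodesic labelled loop, whose words are its turn labels. Hence, given a solution to the word problem of $A$, exhaustive search finds geodesics and solves the word problem of $\Gamma$.

\subsection{Attaching a polygon}

Take geodesic labelled loops representing $y,c\in\Gamma\setminus A$, and $S$-words $z_0,\dots,z_m$. Let $\xi,\xi_c,\eta,\eta_c\in\cL_A$ be the directions from $o$ to $yo,co,y^{-1}o,c^{-1}o$. Put $\xi_i=\xi$ for $i<m$ and $\xi_m=\xi_c$. For a large integer $\nu$ and $w=(yz_0)^\nu y$, we will impose the relation
\begin{equation}\label{e-rel}
(cz_0w)\,z_1\,w\,z_2\cdots w\,z_m=1.
\end{equation}
Assume first that
\begin{enumerate}[label=(P\arabic*)]
\item $z_0\xi$ is at distance at least $\pi$ from $\eta$ and from $\eta_c$ in $\cL_A$.
\end{enumerate}
Then the $m$ labelled loops $cz_0w,w,\dots,w$ are geodesic. Attach along them a Euclidean $m$-gon inscribed in a circle, with the corresponding side lengths, and call the result $\cK'$. As $\nu\to\infty$, the shape of this polygon tends to the regular one.

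Each passage of a side through a point adds a \textbf{flat arc} of length $\pi$ to the link of that point. Since the sides are geodesic, this preserves girth at least $2\pi$, both at points other than $o$ and in $\cL_A$. At $o$ we label each flat arc by the word of the passage, and we write $\cL^1$ for the union of $\cL$ and the flat arcs. The $i$-th corner adds a \textbf{corner arc}, labelled so that its lifts join $a\eta$ to $az_i\xi_i$ for $a\in A$. Its label has the form $\zeta_i=a'z_ia''$, with $a',a''$ independent of $z_i$. New labels are read at the midpoints of the arcs. The group $\Gamma'=\Gamma(\cK',A)$ is the quotient of $\Gamma$ by \eqref{e-rel}.

Let $0<\varepsilon\leq1$ be a lower bound for the lengths of non-trivial reduced paths in $\cL$ whose endpoints are among the images of $\xi,\xi_c,\eta$. We further assume:
\begin{enumerate}[label=(P\arabic*),start=2]
\item $m>4\pi/\varepsilon$;
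\item $z_i\xi_i$ is at distance at least $2\pi$ from $\eta$ in $\cL^1_A$, for $1\leq i\leq m$;
\item no two corner arcs of $\cL'_A$ have the same pair of endpoints.
\end{enumerate}
Increasing $\nu\geq2$ only adds parallel copies of flat arcs to $\cL^1$. So (P1), (P3), (P4) and the geodesicity of the loops $y,c$ amount to the non-triviality in $A$ of finitely many words, which are computable and independent of $\nu$. We call them the \textbf{forbidden words} of the polygon.

We say that the polygon has \textbf{size} $\rho\geq 3$ if its angles exceed $\pi-\varepsilon/2$, its circumradius $R$ is at least $10\rho$, and its sides are at distance at least $0.8R$ from the centre. By (P2), any given size is achieved for $\nu$ large. The constant $\beta'\geq\beta$ of $\cK'$ can be taken independent of $\nu$.

\begin{lem}\label{l-poly}
Assume (P1)--(P4), and that the polygon has size $\rho$. Then $\cL'_A$ has girth at least $2\pi$. Let $f\colon X\to X'$ be the natural map.
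\begin{enumerate}[label=(\alph*)]
\item If $d(x,x')\leq\rho$, then $d(x,x')\leq 2d(fx,fx')$. In particular, every non-trivial element of $\ker(\Gamma\to\Gamma')$ moves $o$ by more than $\rho$.
\item If $d(o,go)\leq\rho$, then $\tau'(g)\leq\tau(g)+\kappa\log\rho$, where $\kappa$ is computable and independent of $\nu$, $\rho$ and $A$.
\end{enumerate}
\end{lem}

\begin{proof}
An embedded cycle in $\cL'_A$ with no corner arc, or with at least three, has length at least $2\pi$. So does a cycle with exactly one, by (P3). If there are exactly two, then by (P4) one of the complementary paths is non-trivial, and the length is at least $2(\pi-\varepsilon/2)+\varepsilon$.

(a) The kernel acts freely on $X$, so $f\colon X\to f(X)$ is a covering. The rest of $X'$ consists of copies of the polygon. Radial projection from their centres retracts the $\rho$-neighbourhood of $f(X)$ onto $f(X)$, and multiplies lengths by at most $2$. The paths $f([x,x'])$ and $[fx,fx']$ lie in the ball of radius $\rho$ about $fx$, which is contractible. So the projection of $[fx,fx']$ is homotopic to $f([x,x'])$ in $f(X)$, and lifts to a path from $x$ to $x'$.

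(b) Parametrize $\gamma=f([o,go])$ by arc length. Let $p\in\Gamma'o$, and let $\gamma(s_0)$ be a point of $\gamma$ closest to $p$. By (a), $d(p,\gamma(s))\geq|s-s_0|/4$. By CAT(0) comparison, the direction from $p$ to $\gamma(s)$ moves at speed at most $4/|s-s_0|$. It therefore travels at most $8\log\rho$ over the range $|s-s_0|\geq1$.

Over the range $|s-s_0|\leq1$, the points of $\Gamma'o$ cut $\gamma$ into a number of pieces bounded in terms of $\cK$. Each piece is geodesic in $X'$, so it subtends less than $\pi$ at $p$.

If $p\notin\gamma$, the directions from $p$ to $o$ and to $go$ are thus at distance $O(\log\rho)$. If $p\in\gamma$, each of them is within $O(\log\rho)$ of the corresponding direction of $\gamma$, and the label between the directions of $\gamma$ is an old turn label. Finally, a path of length $\ell$ in $\cL'$ has a label of length at most $\beta'(\ell/\pi+1)$.
\end{proof}

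\subsection{Protecting subgroups}

Let $k\geq3$, $D\leq A$, and let $Y\subset\Gamma$ be finite. Put $H=\langle D,Y\rangle$. The pair $(D,Y)$ is \textbf{$(k,C)$-tame} if the following hold, where $h=d_0y_1d_1\cdots y_rd_r$, with $d_i\in D$ and $y_i\in Y^{\pm1}$, ranges over the reduced words of $D*F(Y)$.
\begin{enumerate}[label=(T\arabic*)]
\item $d(o,ho)\geq kr$.
\item $|d_i|\leq\tau(h)+C$ for all $i$.
\item $\Pi(h)\subset B(C)DB(C)$.
\item For each $g\in\Gamma\setminus A$, at most $k$ cosets $aD\in A/D$ satisfy $ga\in AH$.
\end{enumerate}
By (T1), $H=D*F(Y)$ and $H\cap A=D$. The pair $(D,\varnothing)$ is always $(k,0)$-tame.

Attaching to $\cK$ a loop $x$ at $o$ replaces $\Gamma$ by $\Gamma*\langle x\rangle$, and $X$ by a tree of copies of $X$. If $g=g_0x^{\pm1}g_1\cdots x^{\pm1}g_s$ is in normal form, then $[o,go]$ is a concatenation of $x$-edges and translates of the segments $[o,g_jo]$. Moreover $\Pi(g)=\bigcup_j\Pi(g_j)$. In particular tame pairs remain tame.

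\begin{lem}\label{l-loop}
Let $(D,Y)$ be $(k,C)$-tame. Let $u_1,\dots,u_k$ and $v_1,\dots,v_k$ be elements of $\Gamma$ such that the cosets $u_iH$ are distinct and the cosets $v_iH$ are distinct. Suppose that $d(o,uo)\leq\mu$ and $\tau(u)\leq\mu'$ for each of these $2k$ elements $u$. Attach a loop $x$ of length $k+4\mu$, and put
\[Y'=Y\cup\{v_i^{-1}xu_i:1\leq i\leq k\},\qquad H'=\langle D,Y'\rangle.\]
Then $(D,Y')$ is $(k,C+2\mu')$-tame, $H'\cap\Gamma=H$, and $xu_iH'=v_iH'$ for all $i$.
\end{lem}

\begin{proof}
Consider a reduced word $h$ with $s\geq1$ new letters, separated by $h_0,\dots,h_s\in H$. It expands as $g_0x^{\pm1}\cdots x^{\pm1}g_s$, where $g_j=uh_jv^{-1}$ for some $u,v\in\{1,u_i,v_i\}$. No $x$ cancels. Indeed, a cancellation requires $u_ih_ju_{i'}^{-1}=1$ or $v_ih_jv_{i'}^{-1}=1$, hence $i=i'$ and $h_j=1$, and then $h$ is not reduced. So $H'\cap\Gamma=H$, and
\[d(o,ho)\geq s(k+4\mu)+\sum_{j=0}^s\bigl(d(o,h_jo)-2\mu\bigr)\geq ks+\sum_{j=0}^s d(o,h_jo).\]
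This gives (T1). Conditions (T2) and (T3) follow from $\Pi(h)=\bigcup_j\Pi(g_j)$ and \eqref{e-Pi}.

For $g\in\Gamma$, (T4) is inherited since $H'\cap\Gamma=H$. If the normal form of $g$ ends with $xg'$, then $ga\in AH'$ forces $g'a\in u_iH$ for some $i$. This leaves at most $k$ possibilities for $aH$, hence for $aD$. The ending $x^{-1}g'$ is treated in the same way.
\end{proof}

\begin{lem}\label{l-protect}
Let $(D,Y)$ be $(k,C)$-tame, and attach a polygon as in Lemma \ref{l-poly}. Suppose that
\begin{enumerate}[label=(P\arabic*),start=5]
\item no $\zeta_i$ lies in $B(C+\beta)DB(C+\beta)$.
\end{enumerate}
Then $f([o,ho])$ is geodesic for every $h\in H$, and $(D,Y)$ is $(k,C+\beta')$-tame in $\Gamma'$.
\end{lem}

\begin{proof}
If $f([o,ho])$ is not geodesic, the two directions at one of its turns are joined in $\cL'_A$ by a reduced path of length less than $\pi$. This path leaves $\cL_A$, contains no flat arc, and so contains exactly one corner arc. Hence the turn label lies in $B(\beta)\zeta_i^{\pm1}B(\beta)$, contradicting (T3) and (P5).

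So distances and turn labels of elements of $H$ are unchanged, and (T1)--(T3) follow. Next, $AHA$ injects into $\Gamma'$. Indeed, if $g_1,g_2\in AHA$ have the same image, then $f([o,g_1o])$ and $f([o,g_2o])$ are the same geodesic. Their lifts coincide, so $g_1^{-1}g_2\in A$, and $g_1=g_2$. If $g'\in\Gamma'\setminus A$ violated (T4), each of the $k+1$ cosets would provide a lift of $g'$ in $AHA$. These lifts coincide, so (T4) would fail in $\Gamma$.
\end{proof}

\begin{lem}\label{l-exist}
Let $y,c\in\Gamma\setminus A$, and let finitely many tame pairs $(D,Y)$ be given. Let $L\leq A$ be infinite and non-abelian, with no finite orbit on any of the sets $A/D$. Then there are $m$ and $z_0,\dots,z_m\in L$ satisfying (P1)--(P4), and (P5) for all these pairs.
\end{lem}

\begin{proof}
Choose $m$ as in (P2), and then the $z_i$ successively. Conditions (P1) and (P3) exclude finitely many values of $z_i$, as does (P4) for two arcs with different indices. Condition (P5) excludes finitely many sets $L\cap aDa'$, each of which is empty or a coset of a subgroup of infinite index in $L$. Let $E\subset L$ be the set excluded so far. Two distinct lifts of the $i$-th arc have the same endpoints only if $\xi_i=s\eta$ for some $s\in A$ and $(z_is)^2=1$.

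By Neumann's lemma, it remains to rule out that $(zs)^2=1$ for all $z\in L\setminus E$. Suppose so, and let $g,g'\in L$. By Neumann's lemma again, there is $z\in L$ such that $z,gz,g'z,gg'z\notin E$. Then conjugation by $zs$ inverts each of $g$, $g'$ and $gg'$. Hence $g$ and $g'$ commute, and $L$ is abelian, a contradiction.
\end{proof}

\subsection{Sequences of steps}

Let $\cK_0$ be one loop $b$ of length $1$, so that $\Gamma_0=A*\langle b\rangle$. Put $\rho_0=0$ and $Y_{k,0}=\varnothing$ for all $k$. A \textbf{step} from $\cK_{n-1}$ to $\cK_n$ is one of the following:
\begin{itemize}
\item the attachment of a polygon;
\item the attachment of a loop $x$ as in Lemma \ref{l-loop}, for one value of $k$ and for $\Sigma$-words $u_i,v_i$, followed by the attachment of a polygon with $y=b$ and $c=x$.
\end{itemize}
In the second case $Y_{k,n}$ is $Y_{k,n-1}$ enlarged as in Lemma \ref{l-loop}. The other sets $Y$ are unchanged. Since \eqref{e-rel} expresses $x$ in terms of $\Sigma$, each $\Gamma_n(A)=\Gamma(\cK_n,A)$ is a quotient of $F(\Sigma)$. For a finite or infinite sequence of steps, let $\Gamma_\infty(A)$ be the direct limit.

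An $S$-group $A$ is \textbf{admissible} if no forbidden word is trivial in $A$. A subgroup $D\leq A$ is \textbf{$k$-admissible} if the cosets in Lemma \ref{l-loop} are distinct at each step that enlarges $Y_{k,n}$, and (P5) holds at each step with $Y_{k,n}\neq\varnothing$. In that case $(D,Y_{k,n})$ is $(k,C_n)$-tame, where $C_n$ is computed from Lemmas \ref{l-loop} and \ref{l-protect}. Here we take $\mu$ to be the largest length of the words $u_i,v_i$, and obtain $\mu'$ from \eqref{e-tau} below.

As part of the definition of a step, the size $\rho_n\in\N$ of its polygon must exceed $\rho_{n-1}$, $\beta_n$, $C_n$ and the lengths of its forbidden words. It must also satisfy
\[\lambda_{n-1}(\rho_n+\rho_{n-1})+\kappa_n\log\rho_n\leq\lambda_n\rho_n,\qquad\text{where }\lambda_n=2-2^{-n}.\]
The quantities $\beta_n,C_n,\kappa_n$ and the forbidden words do not depend on $\rho_n$. So $\rho_n$ can be chosen last, and as large as we like.

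For admissible $A$ and every $\Sigma$-word $w$, we have $d(o,wo)\leq|w|$ and
\begin{equation}\label{e-tau}
\tau_n(w)\leq\lambda_n(|w|+\rho_n).
\end{equation}
Indeed, \eqref{e-tau} is clear for $n=0$. By induction and Lemma \ref{l-poly}(b), $\tau_n(w)\leq\lambda_n\rho_n$ when $|w|\leq\rho_n$. The general case follows since $\tau_n$ is subadditive.

For a non-empty $\Sigma$-word $w$, let $n(w)$ be the largest $n$ with $\rho_n\leq2|w|$.

\begin{prop}\label{p-local}
Fix a sequence of steps and a non-empty $\Sigma$-word $w$, and put $n=n(w)$.
\begin{enumerate}[label=(\alph*)]
\item From $w$ and the first $n$ steps one can compute a collection of sets of $S$-words of length at most $8|w|$, called \textbf{certificates} for $w$, with two properties. If $\cR$ is a certificate, then $w=1$ in $\Gamma_n(\langle S\mid\cR\rangle)$. If $A$ is admissible and $w=1$ in $\Gamma_\infty(A)$, then the set of relations of $A$ of length at most $8|w|$ is a certificate.
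\item Let $A$ be admissible and $D$ be $k$-admissible. Then $w\in\langle D,\bigcup_jY_{k,j}\rangle\leq\Gamma_\infty(A)$ if and only if, for some $d_i\in D$,
\begin{equation}\label{e-memb}
w=d_0y_1d_1\cdots y_rd_r\ \text{ in }\Gamma_n(A),\qquad r\leq|w|,\quad y_i\in Y_{k,n}^{\pm1},\quad |d_i|\leq8|w|.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{e-tau}, $\tau_n(w)\leq6|w|$ for every $S$-group that is admissible for the first $n$ steps. Also $\beta_n$, $C_n$ and the lengths of the forbidden words of these steps are at most $2|w|$.

(a) Let $\cR$ be a set of words of length at most $8|w|$, and put $A'=\langle S\mid\cR\rangle$. Reject $\cR$ if it contains a forbidden word of the first $n$ steps. Otherwise search in parallel for:
\begin{enumerate}[label=(\roman*)]
\item a derivation of $w=1$ in $\Gamma_n(A')$;
\item a word of length at most $8|w|$ that is trivial in $A'$ and is not in $\cR$;
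\item a derivation that $w$ equals, in $\Gamma_n(A')$, either an $S$-word of length at most $8|w|$ not in $\cR$, or a non-constant labelled loop, locally geodesic away from $o$, whose inequations have length at most $8|w|$ and are not in $\cR$.
\end{enumerate}
If (ii) never succeeds, then $A'$ is admissible for the first $n$ steps, so (i) or (iii) succeeds by \S\ref{ss-lab}. Thus the procedure halts. Declare $\cR$ a certificate if (i) succeeds first.

Let $A$ be admissible with $w=1$ in $\Gamma_\infty(A)$, and let $\cR$ be its set of relations of length at most $8|w|$. By Lemma \ref{l-poly}(a), $w=1$ already in $\Gamma_n(A)$. Search (ii) cannot succeed. Nor can (iii), since this would give $w\neq1$ in $\Gamma_n(A)$. So $\cR$ is a certificate.

(b) Suppose that $w=h$ in $\Gamma_j(A)$, with $h\in\langle D,Y_{k,j}\rangle$ and $j>n$. By Lemma \ref{l-protect}, $d(o,ho)\leq|w|$ already before the polygon of step $j$ is attached. So $w^{-1}h$ moves $o$ by at most $2|w|<\rho_j$, and is already trivial by Lemma \ref{l-poly}(a). By Lemma \ref{l-loop}, $w\in\langle D,Y_{k,j-1}\rangle$ in $\Gamma_{j-1}(A)$. We descend to $j=n$, where (T1) and (T2) give \eqref{e-memb}. The converse is clear.
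\end{proof}

\section{The envelope}\label{s-env}

Let $e$ be a program that lists reduced words over a finite alphabet $\Sigma$, and let $W_e\lhd F(\Sigma)$ be their normal closure. Let $w_j$ be the word listed at time $j$, or the empty word if there is none. We may assume that $|w_j|\leq j$. Put
\[P_e=\Bigl\langle\Sigma,p,q\Bigm| w_j\prod_{i=1}^{100j}pq^{100j^2+i},\ j\geq1\Bigr\rangle.\]
The exponents of $q$ are all distinct, so this presentation is $C'(1/6)$. By Greendlinger's lemma \cite[Chapter V]{LS}, the generators have infinite order and the word problem is solvable, uniformly in $e$. Killing $p$ and $q$ gives $F(\Sigma)/W_e$.

Let $P$ be the direct sum of the groups $P_e$, over all alphabets $\{1,\dots,n\}$ and all programs. List the generators of all the summands effectively as $g_1,g_2,\dots$. Let $U\leq P^{\Z}\rtimes\Z$ be generated by the shift and by the function $f$ with $f(2^i)=g_i$ and all other values trivial. Put $U_0=U\cap P^\Z$.

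The supports of two distinct shifts of $f$ share at most one point. So a product of shifts of $f^{\pm1}$ is trivial exactly when each shift has exponent sum zero and the product is trivial at the finitely many shared points. Hence $U$ has solvable word problem.

Let $\chi_e\colon U_0\to P_e$ be evaluation at $0$ followed by projection. It does not increase word length. For a generator $x$ of $P_e$, let $f_x$ be the shift of $f$ with value $x$ at $0$. By the previous paragraph,
\begin{equation}\label{e-lift}
\text{every relation of $P_e$ with zero exponent sums is satisfied by the elements $f_x$.}
\end{equation}

By Theorem \ref{t-BORS}, $U$ is undistorted in a finitely presented group $K_0$ with solvable word problem. Applying the theorem to a direct product, we may also include in $K_0$ any given finitely generated group with solvable word problem. Embed $K_0$ diagonally in $K=K_0\wr\Z/\ell\Z$. Generate $K$ by the set $S_K$ of products $(g,1,\dots,1)\varsigma$, where $g$ is trivial or a generator of $K_0$ and $\varsigma$ generates $\Z/\ell\Z$. Each letter contributes to only one coordinate, so lengths in $K_0$ are multiplied by at least $\ell$. For $\ell$ large we get
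\[|u|_U\leq|u|_K/100\qquad\text{for all }u\in U.\]
The group $K$ is finitely presented with solvable word problem, and membership in $U_0$ is decidable.

From now on $S=S_K\sqcup\{\sigma\}$ and $\Sigma=S\sqcup\{b\}$, and $e$ lists words over this alphabet.

Let $Q$ be a quotient of $P_e$, and let $\psi\colon U_0\to Q$ be induced by $\chi_e$. Identify $Q$ with $U_0/\ker\psi$, and put
\[\mathcal X=(K/\ker\psi\times\Z_{\geq0})\sqcup(Q\times\Z_{<0}).\]
Let $K$ act by left multiplication on the first part and trivially on the second. Let $\sigma$ act by $(g,n)\mapsto(g,n+1)$ on the \textbf{column} $Q\times\Z$, and trivially elsewhere. These permutations commute with the free right action of $Q$. We call the $Q$-orbits \textbf{blocks}; they are permuted transitively.

Define the $S$-group $A(Q)$ as the image of $K*\langle\sigma\rangle$ in $K\times\Sym(\mathcal X)$, where $\sigma$ has trivial image in $K$. It contains $K$. For $u\in U_0$, the commutator $[u,\sigma]$ multiplies the block $Q\times\{0\}$ by $\psi(u)$ and fixes all other points. So
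\[\varphi(\psi(u))=[u,\sigma]\]
defines an embedding $\varphi\colon Q\to A(Q)$. Note that $\varphi(Q)$ commutes with $\sigma U_0\sigma^{-1}$.

\begin{lem}\label{l-env}
\begin{enumerate}[label=(\alph*)]
\item If $Q\neq1$, then (A2) holds for $\varphi(Q)\leq A(Q)$.
\item Given $e$ and an $S$-word $v$, an algorithm either recognizes that $v\neq1$ in every $A(Q)$, or returns a finite set $\delta(v)$ of words of length at most $|v|/100$. In the second case, $v=1$ in $A(Q)$ if and only if all the words of $\delta(v)$ are trivial in $Q$.
\item If $v\in\varphi(Q)$, then $v=\varphi(w)$ for a word $w$ with $|w|\leq|v|/100$.
\item If $Q'=Q/R$, then $A(Q')$ is the quotient of $A(Q)$ by the normal closure of $\varphi(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) An element that preserves the block $Q\times\{0\}$ acts on it as an element of $\varphi(Q)$, so it lies in $Z\varphi(Q)$. Any other element, such as $\sigma$, conjugates $\varphi(Q)$ to a subgroup supported on a different block.

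(b) We may assume that $v$ has trivial image in $K$. Apply the letters of $v$ one at a time. A block whose trajectory avoids the column is then fixed pointwise. So $v=1$ if and only if every cyclic permutation $v'$ of $v$ fixes every point $(1,n)$.

We can compute $v'(1,n)=(u\ker\psi,n')$ independently of $Q$, with $u\in K$ a product of some of the letters of $v$. For $|n|>|v|$ we have $u=1$, and $n'-n$ depends only on the sign of $n$. It therefore suffices to consider $|n|\leq|v|+1$. If $n'\neq n$ or $u\notin U_0$ in one of these cases, then $v\neq1$. Otherwise let $\delta(v)$ consist of words for the elements $\chi_e(u)$. They can be found with length at most $|u|_U\leq|v|/100$.

(c) Apply the same computation to $v(1,0)$.

(d) An element of the kernel is trivial in $K$ and preserves every block. By the proof of (b), it acts non-trivially on only finitely many blocks. On each of these it agrees with a conjugate of an element of $\varphi(R)$.
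\end{proof}

In particular, $\widetilde A=A(P_e)$ has solvable word problem, uniformly in $e$. All other groups $Q$ below are quotients of $F(\Sigma)/W_e$. For them we delete $p$ and $q$ from the words in (b) and (c), and regard these as $\Sigma$-words.

\section{Construction of the group $M$}\label{s-fix}

\subsection{The fixed point}

Given a program $e$ and a sequence of steps, define a set $\cV$ of $S$-words and a set $\cW$ of $\Sigma$-words as follows:
\begin{itemize}
\item $v\in\cV$ if $v=1$ in $\widetilde A$, or if $\delta(v)$ is defined and contained in $\cW$;
\item $w\in\cW$ if $w$ is empty, or if some subset of $\cV$ is a certificate for $w$.
\end{itemize}
Since $8/100<1$, this is a recursion on length. Membership of a word of length $\ell$ can be computed from $e$ and the steps with $\rho_n\leq2\ell$.

In \S\ref{ss-builder} we describe an algorithm, the \textbf{builder}, which takes $e$ as input and outputs a sequence of steps. For the moment the sequence may be finite, and we use only that the builder obeys the following rules.
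\begin{enumerate}[label=(R\arabic*)]
\item To test membership of a word of length $\ell$, it uses the steps already output, and it takes every later $\rho_n$ greater than $2\ell$. Its answers therefore agree with the sets defined by the whole sequence.
\item Before it outputs a step, it checks that no forbidden word of this step is in $\cV$.
\end{enumerate}
By the recursion theorem, we can fix a program $e$ that lists exactly the reduced $\Sigma$-words that are trivial in some $\Gamma_n(\widetilde A)$, where $\widetilde A=A(P_e)$ and the steps are those output by the builder on input $e$. Thus
\[F(\Sigma)/W_e=\Gamma_\infty(\widetilde A).\]
Put $Q_0=\Gamma_\infty(\widetilde A)$ and $Q_{j+1}=\Gamma_\infty(A(Q_j))$. By induction, each $Q_{j+1}$ is a quotient of $Q_j$. Let $M$ be the direct limit and put $A=A(M)$. By Lemma \ref{l-env}(b), $A$ is the direct limit of the groups $A(Q_j)$. Hence $M=\Gamma_\infty(A)$.

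\begin{prop}\label{p-fix}
The sets $\cV$ and $\cW$ consist exactly of the words that are trivial in $A$ and in $M$, respectively. The group $A$ is admissible, and so it embeds in $M$.
\end{prop}

\begin{proof}
The words of $\cV$ and $\cW$ are trivial in $A$ and $M$, by induction on length.

Conversely, suppose that all relations of an $S$-group $A'$ lie in $\cV$. By (R2), $A'$ is admissible. By Proposition \ref{p-local}(a), all relations of $\Gamma_\infty(A')$ lie in $\cW$. The relations of $\widetilde A$ lie in $\cV$ by definition, so those of $Q_0$ lie in $\cW$. If the relations of $Q_j$ lie in $\cW$, then those of $A(Q_j)$ lie in $\cV$, and so those of $Q_{j+1}$ lie in $\cW$. Pass to the limit, and apply (R2) once more.
\end{proof}

We now have an embedding $\varphi\colon M\to A\leq M$. Let $G$ be its ascending HNN extension.

\begin{prop}\label{p-fp}
The group $G$ is finitely presented.
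\end{prop}

\begin{proof}
Let $R$ be the kernel of $F(\Sigma,p,q)\to P_e$, and let $R_0\leq R$ consist of the words with zero exponent sums. The group $R/R_0$ is finitely generated abelian, and killing $p,q$ maps $R$ onto $W_e$. So $W_e$ is generated by the image of $R_0$ and a finite set $W'$.

Write each $f_x$ as a word in $S_K$. Let $\widehat G$ be generated by $\Sigma$ and $t$, subject to the following finitely many relations, all of which hold in $G$:
\begin{enumerate}
\item the defining relations of $K$, and the words of $W'$;
\item $[g,\sigma]$ commutes with $\sigma h\sigma^{-1}$, for all $g,h\in\{f_x^{\pm1}:x\in\Sigma\cup\{p,q\}\}$;
\item $[f_p,\sigma]=[f_q,\sigma]=1$, and $txt^{-1}=[f_x,\sigma]$ for $x\in\Sigma$.
\end{enumerate}
In any group, $[gu,\sigma]=g[u,\sigma]\sigma g^{-1}\sigma^{-1}$. By (2) and induction on length, $u\mapsto[u,\sigma]$ is therefore a homomorphism from $\langle f_x\rangle\leq K$ to $\widehat G$. By \eqref{e-lift} and (3), it follows that $twt^{-1}=1$ in $\widehat G$ for every $w$ in the image of $R_0$. Together with (1), this shows that all relations of $Q_0=F(\Sigma)/W_e$ hold in $\widehat G$.

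Suppose that the relations of $Q_j$ hold in $\widehat G$. By Lemma \ref{l-env}(d), $Q_{j+1}$ is obtained from $Q_0=\Gamma_\infty(\widetilde A)$ by killing $\varphi(p)$, $\varphi(q)$, and the elements $\varphi(w)$ for the $\Sigma$-words $w$ that are trivial in $Q_j$. By (3), the first two are trivial in $\widehat G$, and $\varphi(w)=twt^{-1}=1$ in $\widehat G$. So the relations of $Q_{j+1}$ hold in $\widehat G$. Hence all relations of $M$ do, and $\widehat G=G$.
\end{proof}

\subsection{The subgroups $H_k$}

Let $H_k$ be the smallest subgroup of $M$ that contains $Y_k=\bigcup_nY_{k,n}$ and satisfies $\varphi(H_k)\leq H_k$. Put $D_k=\varphi(H_k)$. Define a set $\cD_k$ of $S$-words and a set $\cH_k$ of $\Sigma$-words by recursion on length:
\begin{itemize}
\item $v\in\cD_k$ if $v=\varphi(w)$ in $A$ for some $w\in\cH_k$ with $|w|\leq|v|/100$;
\item $w\in\cH_k$ if $w$ is empty, or if \eqref{e-memb} holds with words $d_i\in\cD_k$.
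\end{itemize}
By Proposition \ref{p-fix} and \S\ref{ss-lab}, equalities in $A$ and in $\Gamma_n(A)$ can be decided by testing membership in $\cV$. So the builder can also test membership in $\cD_k$ and $\cH_k$, subject to (R1). It obeys one more rule.
\begin{enumerate}[label=(R\arabic*),start=3]
\item Before it outputs step $n$, it checks (P5) against $\cD_k$ for each $k$ with $Y_{k,n}\neq\varnothing$. If the step attaches a loop for $k$, it also checks that $u_i^{-1}u_j$ and $v_i^{-1}v_j$ are not in $\cH_k$ for $i\neq j$.
\end{enumerate}

\begin{prop}\label{p-sub}
The sets $\cD_k$ and $\cH_k$ consist exactly of the words representing elements of $D_k$ and of $H_k$, respectively. The subgroup $D_k$ is $k$-admissible, and $H_k=\langle D_k,Y_k\rangle$.
\end{prop}

\begin{proof}
The words of $\cD_k$ and $\cH_k$ represent elements of $D_k$ and $H_k$, by induction on length.

Suppose that every word representing an element of a subgroup $D\leq A$ lies in $\cD_k$. We claim that $D$ is $k$-admissible, and argue by induction on the step $n$. Suppose that step $n$ attaches a loop for $k$, and that one of the words $w=u_i^{-1}u_j$ or $v_i^{-1}v_j$, $i\neq j$, lies in $\langle D,Y_{k,n-1}\rangle\leq\Gamma_{n-1}(A)$. By (R1), $n(w)\leq n-1$. Proposition \ref{p-local}(b), applied to the first $n-1$ steps, gives $w\in\cH_k$, contrary to (R3). Condition (P5) follows directly from (R3). This proves the claim.

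By Proposition \ref{p-local}(b), every word representing an element of $\langle D,Y_k\rangle$ now lies in $\cH_k$. By Lemma \ref{l-env}(c), every word representing an element of $\varphi(\langle D,Y_k\rangle)$ lies in $\cD_k$. Start from $D=1$ and iterate $D\mapsto\varphi(\langle D,Y_k\rangle)$. This gives an increasing sequence of subgroups with union $D_k$, and the proposition follows.
\end{proof}

\subsection{The builder}\label{ss-builder}

The builder runs through a computable list of all tasks of the two kinds below. It treats $\cV$, $\cD_k$ and $\cH_k$ as the word and membership problems that they describe. In each step it chooses the size of the polygon last.

\smallskip\emph{Transitivity tasks.} The data are $k\in I$ and $\Sigma$-words $u_1,\dots,u_k,v_1,\dots,v_k$. If the cosets $u_iH_k$ are not distinct, or the cosets $v_iH_k$ are not distinct, the builder moves on. Otherwise it attaches the loop $x$ of Lemma \ref{l-loop}. It then searches for $z_0,\dots,z_m\in A$ satisfying (P1)--(P5) with $y=b$ and $c=x$, and outputs the step.

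\smallskip\emph{Generation tasks.} The data are a $\Sigma$-word $y$, an element $c\in\{b\}\cup bS$, and finitely many $S$-words generating a subgroup $L\leq A$. The edge $b$ is geodesic in every complex, so $c\notin A$. The builder computes geodesics for $y$ and $c$ in the current complex. If $y\in A$ or $L$ is abelian, it moves on. Otherwise it searches in parallel for a finite $L$-orbit in some $A/D_k$ with $k\in I$, and for $z_0,\dots,z_m\in L$ satisfying (P1)--(P5). If the first search succeeds first, it moves on. If the second does, it outputs the polygon.

\smallskip
In both kinds of task, (P5) is required for the finitely many $k$ whose set $Y$ is non-empty. So the rules (R1)--(R3) are respected.

\begin{proof}[Proof of Theorem \ref{t-M}]
Propositions \ref{p-fix} and \ref{p-sub} hold whether or not the builder completes all its tasks. So all its membership tests terminate with correct answers. The group $A$ is non-abelian by Lemma \ref{l-env}(a), and the powers of $\sigma$ show that each $D_k$ has infinite index in $A$. Lemma \ref{l-exist} therefore shows that the search in a transitivity task succeeds. It also shows that one of the two searches in a generation task succeeds. Hence every task is completed.

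Infinitely many transitivity tasks produce a step, so $\rho_n\to\infty$. It follows that $\cW$ is decidable and $M$ has solvable word problem. The group $M$ contains $K_0$, we have $b\notin A$, and $G$ is finitely presented by Proposition \ref{p-fp}. We verify (A1)--(A5), using that finitely many equations that hold in $M$ already hold in some $\Gamma_n(A)$.

(A1) In each $\Gamma_n(A)$, a non-trivial element of $A$ fixes only $o$. So $A$ is malnormal in $\Gamma_n(A)$, and hence in $M$. If $\langle a,y\rangle$ is finite in $M$, then it is finite in some $\Gamma_n(A)$ and fixes a point of the CAT(0) complex. This point is $o$, so $y\in A$.

(A2) This is Lemma \ref{l-env}(a).

(A3) The transitivity tasks make $M$ act $k$-transitively on $M/H_k$. Each pair $(D_k,Y_{k,n})$ is tame, so $H_k\cap A=D_k$. Let $1\neq h\in H_k\cap gAg^{-1}$. For $n$ large, $h$ fixes $go$. By (T1), $h$ is conjugate in $D_k*F(Y_{k,n})$ into $D_k$. So its unique fixed point $go$ lies in $H_ko$, and $g\in H_kA$.

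(A4) The bound $k$ follows from (T4). Let $g\in M\setminus A$ be given by a $\Sigma$-word, and suppose that $A\omega_k\cap gA\omega_k\neq\varnothing$. Then in some $\Gamma_n(A)$ we have $g\in AhA$ with $h\in\langle D_k,Y_{k,n}\rangle\setminus D_k$. By (T1), $k\leq d(o,ho)=d(o,go)\leq|g|$.

(A5) Let $y$ and $L$ be as in (A5). For each $c\in\{b\}\cup bS$, the generation task with data $y,c,L$ outputs a polygon. Its relation \eqref{e-rel} puts $c$ in $\langle y,L\rangle$. These elements $c$ generate $M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} L.~Bartholdi and R.~Mikhailov, \emph{Every countable group embeds in a group of type $\mathrm{FP}_n$}, arXiv:2609.37562.

\bibitem{BORS} J.-C.~Birget, A.~Yu.~Olshanskii, E.~Rips and M.~V.~Sapir, \emph{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002), 467--518.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

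\bibitem{Dix} J.~D.~Dixon, \emph{Most finitely generated permutation groups are free}, Bull. London Math. Soc. 22 (1990), 222--226.

\bibitem{DM} J.~D.~Dixon and B.~Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem{FLMMS} P.~Fima, F.~Le Ma\^itre, S.~Moon and Y.~Stalder, \emph{A characterization of high transitivity for groups acting on trees}, arXiv:2003.11116.

\bibitem{Hig} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{HO} M.~Hull and D.~Osin, \emph{Transitivity degrees of countable groups and acylindrical hyperbolicity}, Israel J. Math. 216 (2016), 307--353.

\bibitem{LBMB} A.~Le Boudec and N.~Matte Bon, \emph{Triple transitivity and non-free actions in dimension one}, arXiv:1906.05744.

\bibitem{LBMB2} A.~Le Boudec and N.~Matte Bon, \emph{Confined subgroups and high transitivity}, arXiv:2012.03997.

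\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{McD} T.~P.~McDonough, \emph{A permutation representation of a free group}, Quart. J. Math. Oxford 28 (1977), 353--356.

\bibitem{Neu} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. 29 (1954), 236--248.

\bibitem{NN} B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959), 465--479.

\bibitem{Ols} A.~Yu.~Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993), 365--409.

\bibitem{OS} A.~Yu.~Olshanskii and M.~V.~Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 96 (2002), 43--169.

\bibitem{Rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982), 45--47.

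\bibitem{Rog} H.~Rogers, \emph{Theory of recursive functions and effective computability}, McGraw-Hill, 1967.

\bibitem{Ryb} E.~Rybak, \emph{Boundary dynamics, triple transitivity, and mixed identities in weakly hyperbolic groups}, arXiv:2605.14159.

\end{thebibliography}

\end{document}
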